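\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\e{\epsilon}\def\p{\partial}\def\na{\nabla}
\def\Om{\Omega}\def\G{\mathcal G}
\def\bu{\boldsymbol u}\def\bv{\boldsymbol v}\def\ba{\boldsymbol a}\def\bg{\boldsymbol g}
\def\bU{\boldsymbol U}\def\bE{\boldsymbol E}\def\bF{\boldsymbol F}\def\bk{\boldsymbol k}
\def\be{\boldsymbol e}\def\bn{\boldsymbol n}\def\bt{\boldsymbol\tau}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Flow past a rotating cylinder]{Stationary Navier--Stokes flow past a rotating cylinder: existence at large Reynolds number and the Magnus force}
\author{Claude}
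\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct stationary solutions of the 2D Navier--Stokes equations past a rotating circular cylinder, with the no-slip condition and a prescribed nonzero velocity at infinity. The Reynolds number may be arbitrarily large, provided that the ratio of the peripheral speed to the stream speed exceeds a fixed constant. As the viscosity vanishes, the solutions converge to a potential flow whose circulation is selected by the periodicity of the Prandtl layer, as Glauert predicted in 1957. The lift converges to the Kutta--Joukowski value, and the drag is exponentially small. The same conclusions hold for any smooth obstacle whose wall speed is close to that of a potential flow without stagnation points on the wall. The proof couples a frequency decomposition on the closed streamlines around the body with an Oseen estimate on the whole plane.
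\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\R^2$ be a compact set bounded by a smooth Jordan curve, and let $D=\R^2\setminus K$. This paper is about the stationary flow past $K$,
\begin{equation}\label{ns}
\left\{\begin{array}{ll}
\bu\cdot\na\bu+\na p-\nu\Delta\bu=0,\quad \dv\bu=0&\text{in }D,\\[3pt]
\bu=f\bt&\text{on }\p D,\\[3pt]
\bu\to\delta\be_1&\text{as }|x|\to\infty .
\end{array}\right.
\end{equation}
Here $\nu>0$ is the viscosity, $\delta>0$ is the stream speed and $f$ is the wall speed. The unit normal $\bn$ points into the fluid, and $\bt=\bn^\perp$, where $x^\perp=(-x_2,x_1)$. With $l$ the arclength, the force on the obstacle is
\[
\bF=(F_1,F_2)=\int_{\p D}\big(\nu(\na\bu+\na\bu^T)-pI\big)\bn\,dl .
\]
Its components are the drag and the lift. In the main example $K$ is the unit disc and $f\equiv1$. This is a rigid cylinder spinning in a uniform stream, the classical setting of the Magnus effect.

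\begin{remark}\label{units}
For a cylinder of radius $a$ and peripheral speed $V$, in a stream of speed $V_\infty$ and viscosity $\nu_*$, one has $\delta=V_\infty/V$ and $\nu=\nu_*/(aV)$. The Reynolds number is $aV_\infty/\nu_*=\delta/\nu$.
\end{remark}

The natural limits as $\nu\to0$ are potential flows. After a dilation, there is a conformal map $m$ of $D$ onto the exterior of the unit disc with $m(x)=x+O(1)$ at infinity. It is smooth up to $\p D$, and $m'\ne0$. Write $\log m=\rho+i\theta$ and $\na^\perp=(-\p_2,\p_1)$. The potential flow with circulation $2\pi\gamma$, and its speed on the wall, are
\begin{equation}\label{euler}
\bu^e_\gamma=\na^\perp\big(\gamma\rho-2\delta\sinh\rho\,\sin\theta\big),\qquad q_\gamma=\bu^e_\gamma\cdot\bt=|m'|(\gamma-2\delta\sin\theta).
\end{equation}
The Euler equations leave $\gamma$ undetermined. If $\gamma>2\delta$, the obstacle is surrounded by closed streamlines, and the Prandtl--Batchelor theory suggests a rule:

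{\bf The circulation is the one for which the boundary layer is periodic along the wall.}

To state this precisely, let $y=\operatorname{dist}(x,K)$, $\zeta=y/\sqrt\nu$ and $q=q_\gamma$. The rule asks for a solution on $\p D\times\R_+$ of the Prandtl system
\begin{equation}\label{prandtl}
\left\{\begin{array}{l}
(q+u_p)\p_l(q+u_p)+v_p\p_\zeta u_p-\p_\zeta^2u_p=q\,\p_lq,\\[3pt]
\p_l(q+u_p)+\p_\zeta v_p=0,\\[3pt]
u_p|_{\zeta=0}=f-q,\quad v_p|_{\zeta=0}=0,\quad u_p|_{\zeta=\infty}=0 .
\end{array}\right.
\end{equation}
Our main theorem justifies the rule for the rotating cylinder.

\begin{theorem}\label{thcyl}
Let $K$ be the unit disc and $f\equiv1$. There are absolute constants $\delta_0,\nu_0,c,C>0$ with the following property. For each $\delta\in(0,\delta_0]$ there is a number
\begin{equation}\label{glauert}
\gamma_0=1-3\delta^2+O(\delta^3)
\end{equation}
such that \eqref{prandtl} has a solution with $\gamma=\gamma_0$. For every $\nu\in(0,\nu_0]$, problem \eqref{ns} has a solution $\bu^\nu\in C^\infty(\overline D)$ with $\na\bu^\nu\in L^2(D)$ and
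\[
\big\|\bu^\nu-\bu^e_{\gamma_0}-u_p(\theta,\zeta)\be_\theta\big\|_{L^\infty(D)}\le C\delta\sqrt\nu .
\]
Its drag and lift satisfy
\[
|F_1|\le\delta^{\,c/\sqrt\nu},\qquad |F_2+2\pi\gamma_0\delta|\le C\delta^2\sqrt\nu .
\]
\end{theorem}

We deduce it from a theorem for general obstacles.

\begin{theorem}\label{thgen}
Let $K$ be as above and $0<\delta_1<1/2$. There are $d_0,\nu_0,c,C>0$, depending only on $K$ and $\delta_1$, with the following property. Let $0<\delta\le\delta_1$, and let $f$ be smooth with
\[
d:=\|f-q_1\|_{C^4(\p D)}\le d_0 .
\]
Then there is $\gamma_0$ with $|\gamma_0-1|\le Cd$ for which \eqref{prandtl} has a solution with $|u_p|\le Cde^{-c\zeta}$. For every $\nu\in(0,\nu_0]$ there are a solution $\bu^\nu\in C^\infty(\overline D)$ of \eqref{ns} with $\na\bu^\nu\in L^2(D)$, and a number $\gamma_\nu$, such that
\begin{gather}
\big\|\bu^\nu-\bu^e_{\gamma_0}-u_p(l,\zeta)\bt\big\|_{L^\infty(D)}+|\gamma_\nu-\gamma_0|\le Cd\sqrt\nu,\label{main1}\\
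|\bF+2\pi\gamma_\nu\delta\,\be_2|\le\delta^{\,c/\sqrt\nu}.\label{main2}
\end{gather}
In \eqref{main1}, the term $u_p\bt$ is set to zero outside a fixed tubular neighbourhood of $\p D$.
\end{theorem}

\begin{remark}
In the units of Remark \ref{units}, a steady flow exists for every viscosity and every stream speed $V_\infty>0$ as soon as $V\ge C(V_\infty+\nu_*/a)$. Its lift coefficient is $|F_2|/\delta^2=2\pi\gamma_0/\delta+O(\sqrt\nu)$. Hence the upper bound $4\pi$ proposed by Prandtl \cite{Pr} fails for steady solutions, as Glauert \cite{Gl} argued it should.
\end{remark}

\begin{remark}
The closest rigorous result is that of Pan and Zhao \cite{PZ}, for the exterior of a disc with $\delta=0$ and $f$ near a constant. A stream changes the problem in two ways. First, it creates a pressure gradient along the wall. The Batchelor--Wood rule $\int f^2=\int q_\gamma^2$ is then no longer valid: it would give $1-\delta^2$ in place of \eqref{glauert}. Second, the stream dominates the vortex at large distances, however small $\delta$ is. The closed streamlines fill only a bounded region, which ends at a separatrix, and vorticity can escape from it into a wake.
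\end{remark}

\begin{remark}
We do not compute $\delta_0$, and we do not claim uniqueness or stability. The method needs closed streamlines around the body, so it does not apply to a cylinder at rest.
\end{remark}

The solvability of \eqref{ns} is a question of Leray \cite{Le}, who constructed solutions with finite Dirichlet integral but could not identify their limit at infinity. Finn and Smith \cite{FS} solved the problem for small data. Leray's solutions were studied further by Amick \cite{Am} and by Korobkov, Pileckas and Russo \cite{KPR}, and Korobkov and Ren \cite{KR} showed that they have the right limit at small Reynolds numbers. At large Reynolds numbers the flow around an obstacle has remained an open problem; see \cite{KZ} for a recent account. Rotation is known to help when the fluid is at rest at infinity, by the work of Hillairet and Wittwer \cite{HW}, of Gallagher, Higaki and Maekawa \cite{GHM}, and of Pan and Zhao \cite{PZ}. To our knowledge, Theorem \ref{thcyl} is the first existence theorem at large Reynolds number for a plane flow past a rigid no-slip body with a prescribed nonzero velocity at infinity.

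Rayleigh \cite{Ra} explained the Magnus force by a potential flow with circulation, without determining the circulation. Glauert \cite{Gl} determined it from a formal power series solution of \eqref{prandtl} and found the coefficient in \eqref{glauert}. Related formal expansions are due to Wood \cite{Wo}, Moore \cite{Mo}, and Wang and Joseph \cite{WJ}; for computations see \cite{MK}. These works do not prove that corresponding Navier--Stokes solutions exist.

Selection by a periodic boundary layer goes back to Batchelor \cite{Ba}, Feynman and Lagerstrom \cite{FL}, and Wood \cite{Wo}. Drivas, Iyer and Nguyen \cite{DIN} constructed such layers in the presence of a pressure gradient. At the Navier--Stokes level, the selection was justified by Fei, Gao, Lin and Tao in a disc and in an annulus \cite{FGLT1,FGLT2}, in periodic channels in \cite{FPZ,JT}, and by Pan, Zhao and Zhao \cite{PZZ} in an expanding annulus with one wall at rest.

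Our starting point is the mechanism of \cite{PZZ}, which builds on \cite{FGLT1} and on the positivity estimate of Guo and Nguyen \cite{GN}. On closed streamlines, transport controls the non-zero frequencies uniformly in the viscosity. The zero frequency is left to diffusion, and a solvability condition for it fixes the free constant of the Euler flow. We carry this mechanism over to \eqref{ns} in three steps.

{\bf\noindent Estimates on the closed streamlines}

Near the body we use the potential and the stream function of $\bu^e_\gamma$ as coordinates, following Boussinesq \cite{Bo}. The linearized vorticity equation then has constant coefficients, and we solve it frequency by frequency, as is done for a pure vortex in \cite{HW}. We measure the vorticity in a weighted $L^1$ norm in the normal variable. In this norm the no-slip condition costs no derivative, and the estimate is uniform in $\nu$. The Prandtl layer alone is therefore a good enough approximate solution.

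{\bf\noindent Estimates on the whole plane}

The layer vorticity is cut off inside the separatrix, which leaves an exponentially small error. By the zero frequency equation, this error is the divergence of a compactly supported field. We remove it by solving a transport--diffusion equation on $\R^2$, in the spirit of inner--outer gluing \cite{DDMW}. An estimate with polynomial loss in $1/\nu$ and $1/\delta$ is enough here. We prove one for every divergence-free drift which differs from the uniform stream by $O(1/|x|)$, so the separatrix needs no separate analysis.

{\bf\noindent Contraction mapping and choice of the circulation}

For each $\gamma$, a contraction argument gives a solution with wall speed $(1+\mu(\gamma))f$. As in \cite{HW}, the intermediate value theorem then yields a circulation with $\mu(\gamma)=0$.

Below, $c$ and $C$ are positive constants which depend only on $K$ and $\delta_1$ and may change between lines. The thresholds $d_0$ and $\nu_0$ are reduced finitely many times. We write $\T=\R/2\pi\mathbb Z$, $\langle n\rangle=1+|n|$, and $\|\cdot\|_r$ for the norm of $L^r(\R^2)$. We use $\curl\bu=\p_1u_2-\p_2u_1$, so that $\curl(\bu^\perp)=\dv\bu$.

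Section \ref{sec2} sets up the coordinates and the norms, and states the properties of the approximate solution. Sections \ref{sec3} and \ref{sec4} contain the linear estimates in the layer and on the plane. Both theorems are proved in Section \ref{sec5}. The construction of the approximate solution is postponed to Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

Assume the hypotheses of Theorem \ref{thgen}. The circulation is a parameter, restricted by
\[
\eta:=d+|\gamma-1|\le\eta_0 .
\]
We set
\[
\beta=\delta/\gamma,\qquad\e=\sqrt{\nu/\gamma},\qquad\Lambda=(\e\beta)^{-1},
\]
and take $\eta_0\le1/2$ so small that $\beta\le\beta_1:=(1+2\delta_1)/4<1/2$. If the velocity is divided by $\gamma$ and the pressure by $\gamma^2$, the data $(\nu,\delta,f)$ in \eqref{ns} become $(\e^2,\beta,f/\gamma)$. The symbol $\Lambda^N$ stands for a power of $\Lambda$ whose exponent obeys the same convention as $C$.

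\subsection{Coordinates on the closed streamlines}

Put $\xi=\rho+i\theta$ and
\[
t+is=w(\xi):=\xi+2i\beta\cosh\xi .
\]
Then $\bU:=\bu^e_\gamma/\gamma=\na^\perp t$ in $D$. Uniformly in $\beta$,
\begin{equation}\label{Ufar}
\bU=\beta\be_1+x^\perp/|x|^2+O(|x|^{-2})\qquad\text{as }|x|\to\infty .
\end{equation}

\begin{lemma}\label{lemcoord}
There are a number $T\ge c\log(1/\delta)$, depending smoothly on $\gamma$, and a collar $\mathcal C\subset\overline D\cap\{|x|\le C/\beta\}$ of $\p D$ which $(s,t)$ maps diffeomorphically onto $\T\times[0,5T]$. On $\mathcal C$, with $h=|\na t|^{-2}$,
\[
c\rho\le t\le2\rho,\qquad h\ge c,\qquad|\na^k_{s,t}h|\le C_ke^{Ct},\qquad|\na^k_{s,t}x|\le C_k/\beta\qquad(k\ge0).
\]
\end{lemma}

\begin{proof}
Fix $b\in(2\beta_1,1)$ and define $\rho_*>0$ by $2\beta\cosh\rho_*=b$. Then $e^{\rho_*}\le1/\beta$. Also $\rho_*\ge c\log(1/\delta)$, because $\beta\le\min(2\delta,\beta_1)$.

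On the convex strip $0\le\rho\le\rho_*$ we have $|w'-1|\le b$, and all higher derivatives of $w$ are bounded by $b$. So $w$ is injective there, and its inverse has bounded derivatives. Moreover $w(\xi+2\pi i)=w(\xi)+2\pi i$, $t=0$ at $\rho=0$, and $1-b\le\p_\rho t\le2$. The image therefore contains $\{0\le t\le5T\}$ for $T=(1-b)\rho_*/5$. Let $\mathcal C$ be the corresponding part of $\{0\le\rho\le\rho_*\}$. The remaining bounds follow from $x=m^{-1}(e^\xi)$ and $h=e^{2\rho}|m'|^{-2}|w'|^{-2}$.
\end{proof}

A set such as $\{t\le2T\}$ always means a subset of $\mathcal C$. Since $T\ge c$, we can fix a small $r_1>0$ such that $(l,y)$ are coordinates on $\overline D\cap\{y\le2r_1\}$ and this set lies in $\{t<T\}$. Let $K_1$ and $K_2$ be the open neighbourhoods of $K$ of widths $r_1$ and $2r_1$.

The stretched variable is $Y=t/\e$. If $\bu=\na^\perp\big(t+\e\Psi(s,Y)\big)$, then by conformality
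\begin{equation}\label{operator}
\begin{aligned}
h\,(\bu\cdot\na-\e^2\Delta)&=(1+\Psi_Y)\p_s-\Psi_s\p_Y-\p_Y^2-\e^2\p_s^2,\\
\gamma\,\bu\cdot\bt|_{\p D}&=q_\gamma(1+\Psi_Y|_{Y=0}).
\end{aligned}
\end{equation}
We abbreviate
\[
B(\Psi,\Om)=\Psi_s\Om_Y-\Psi_Y\Om_s,\qquad h_*(s)=h(s,0)=\gamma^2/q_\gamma^2,\qquad j(s)=f/q_\gamma .
\]
Since $q_\gamma\ge c$, we have $\|j-1\|_{C^4(\T)}\le C\eta$.

\subsection{Function spaces}

For real functions $G=\sum_nG_n(Y)e^{ins}$ on $\T\times\R_+$ and $g=\sum_ng_ne^{ins}$ on $\T$, define
\begin{gather*}
\|G\|_{k,\kappa}=\sum_n\langle n\rangle^k\int_0^\infty e^{\kappa Y}|G_n|\,dY,\qquad[G]_k=\sum_n\langle n\rangle^k\sup_Y|G_n|,\\
\|G\|_{X^{k,\kappa}}=\|G\|_{k+1,\kappa}+\|G_Y\|_{k,\kappa},\qquad\|g\|_{A^k}=\sum_n\langle n\rangle^k|g_n| .
\end{gather*}
We use the Banach spaces $X=X^{0,1/2}$ and $X_+=X^{1,2/3}$. Note that $C^{k+1}(\T)\subset A^k$, and that
\begin{equation}\label{product}
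\|G\tilde G\|_{k,\kappa}\le[G]_k\|\tilde G\|_{k,\kappa},\qquad|\Om(s,Y)|\le e^{-Y/2}\|\Om\|_X .
\end{equation}

For $\e\ge0$, let $\Phi=\G_\e G$ be the bounded solution of $\Phi_{YY}+\e^2\Phi_{ss}=G$ with $\Phi|_{Y=0}=0$. Explicitly,
\[
\Phi_n(Y)=-\int_0^\infty\Gamma_{\e|n|}(Y,Y')G_n(Y')\,dY',\qquad\Gamma_\alpha(Y,Y')=\frac12\int_{|Y-Y'|}^{Y+Y'}e^{-\alpha r}dr .
\]
The kernel satisfies
\[
0\le\Gamma_\alpha\le Y',\quad|\p_Y\Gamma_\alpha|\le1,\quad|\Gamma_\alpha-\Gamma_0|\le\alpha YY',\quad|\p_Y(\Gamma_\alpha-\Gamma_0)|\le\alpha Y' .
\]
Consequently
\begin{align}
[\G_\e G]_k+[\p_Y\G_\e G]_k&\le C\|G\|_{k,1/4},\label{green1}\\
[Y^{-1}(\G_\e-\G_0)G]_k+[\p_Y(\G_\e-\G_0)G]_k&\le C\e\|G\|_{k+1,1/4}.\label{green2}
\end{align}
We write $M_\e G=-\p_Y\G_\e G|_{Y=0}$, that is, $(M_\e G)_n=\int_0^\infty e^{-\e|n|Y}G_n\,dY$. For $\Phi=\G_0(h_*\Om)$ we have $\Phi_Y=-h_*\int_Y^\infty\Om$, and so
\begin{equation}\label{decay}
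|\Phi_Y|+|\Phi_{sY}|+|\Phi_{YY}|\le Ce^{-Y/2}\|\Om\|_X .
\end{equation}

\subsection{The approximate solution}

In the variables $(s,Y)$, the vorticity form of the Prandtl system with wall speed $(1+\mu)f$ is
\begin{equation}\label{limit}
\Om_s-\Om_{YY}=B(\Phi,\Om),\qquad\Phi=\G_0(h_*\Om),\qquad1+\Phi_Y|_{Y=0}=(1+\mu)j .
\end{equation}
The constant $\mu$ is an unknown. The next proposition is proved in Section \ref{sec6}.

\begin{proposition}\label{propapp}
Let $\eta_0$ and then $d_0$ be small. Then \eqref{limit} has a solution $(\Om^a,\mu^a)\in X_+\times\R$, of class $C^1$ in $\gamma$, with
\begin{equation}\label{appbound}
\|\Om^a\|_{X_+}+|\mu^a|\le C\eta,\qquad\|\p_\gamma\Om^a\|_{X_+}\le C,\qquad\p_\gamma\mu^a\ge1/4 .
\end{equation}
The function $\mu^a$ has a zero $\gamma_0$ with $|\gamma_0-1|\le Cd$. Write $\Phi^a=\G_0(h_*\Om^a)$. For $\gamma=\gamma_0$ and $q=q_{\gamma_0}$, the function
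\begin{equation}\label{updef}
u_p(l,\zeta)=q(l)\,\Phi^a_Y\big(s(l),q(l)\zeta/\sqrt{\gamma_0}\big)
\end{equation}
gives a solution of \eqref{prandtl} with $|u_p|\le Cde^{-c\zeta}$, and
\begin{equation}\label{FL}
\Big|\int_{\p D}q(f^2-q^2)\,dl\Big|\le Cd^2\max|\p_lq| .
\end{equation}
\end{proposition}

\section{Linear estimates in the boundary layer}\label{sec3}

\subsection{The zero and non-zero frequencies}

The main estimate of this section is independent of $\e$.

\begin{proposition}\label{propin}
Let $0\le\e\le1$, and let $(k,\kappa)$ be $(0,1/2)$ or $(1,2/3)$. If $\|G\|_{k,\kappa}<\infty$ and $g\in A^{k+1}$, the problem
\begin{equation}\label{lin}
\Om_s-\Om_{YY}-\e^2\Om_{ss}=G,\qquad h_*M_\e\Om+\mu=g
\end{equation}
has a unique solution $(\Om,\mu)=:S_\e(G,g)$ in $X^{k,\kappa}\times\R$, and
\[
\|\Om\|_{X^{k,\kappa}}+|\mu|\le C\big(\|G\|_{k,\kappa}+\|g\|_{A^{k+1}}\big).
\]
If $G=0$, then $\mu=\int_\T gh_*^{-1}ds\big/\int_\T h_*^{-1}ds$.
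\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^1(e^{\kappa Y}dY)$.

{\it Zero frequency.} The only integrable solution of $-\Om_0''=G_0$ is
\[
\Om_0(Y)=-\int_Y^\infty(Y'-Y)G_0(Y')\,dY',
\]
and $\|\Om_0\|+\|\Om_0'\|\le C\|G_0\|$. The boundary condition reads $M_\e\Om=\tilde g$, where $\tilde g=(g-\mu)/h_*$. Its mean is the equation $\int_0^\infty\Om_0\,dY=\tilde g_0$. Since $h_*>0$, this determines $\mu$. It also gives the formula for $G=0$ and the bound
\[
|\mu|+\|\tilde g\|_{A^{k+1}}\le C\big(\|G_0\|+\|g\|_{A^{k+1}}\big).
\]

{\it Non-zero frequencies.} Let $n\ne0$, $\alpha=\e|n|$ and $\lambda=\sqrt{in+\alpha^2}$ with $\operatorname{Re}\lambda>0$. Since $|\arg\lambda|\le\pi/4$ and $\kappa\le2/3<1/\sqrt2$,
\begin{equation}\label{root}
|n|\le|\lambda|^2\le2n^2,\qquad\alpha\le|\lambda|,\qquad\operatorname{Re}\lambda-\kappa\ge c|\lambda| .
\end{equation}
The first inequality comes from the transport term. It plays the part of the positivity estimate in \cite{PZZ}. The equation $-\Om_n''+\lambda^2\Om_n=G_n$ has the particular solution
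\[
P_n(Y)=\frac1{2\lambda}\int_0^\infty e^{-\lambda|Y-Y'|}G_n(Y')\,dY' .
\]
By \eqref{root} and Fubini's theorem, $|\lambda|^2\|P_n\|+|\lambda|\|P_n'\|\le C\|G_n\|$. The unique integrable solution with $\int_0^\infty e^{-\alpha Y}\Om_n\,dY=\tilde g_n$ is
\[
\Om_n=P_n+(\lambda+\alpha)b_ne^{-\lambda Y},\qquad b_n=\tilde g_n-\int_0^\infty e^{-\alpha Y}P_n\,dY .
\]
The second term has norm at most $C|b_n|$, and its derivative has norm at most $C|\lambda||b_n|\le C|n||b_n|$. Hence
\[
|n|\|\Om_n\|+\|\Om_n'\|\le C\big(\|G_n\|+|n||\tilde g_n|\big).
\]
Multiplying by $\langle n\rangle^k$ and summing finishes the proof.
\end{proof}

\subsection{The stream function of the layer}

Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\chi(t)=\vartheta(t/T),\qquad\tilde\chi(t)=\vartheta(t/T-1).
\]
Thus $\tilde\chi=1$ on $\{t\le2T\}$, which contains the support of $\chi$. Products with these cutoffs are extended by zero, either to $D$ or to $\T\times\R_+$. For $\Om\in X$, let $\varphi[\Om]$ be the bounded solution of
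\[
\Delta\varphi=\e^{-1}\chi\,\Om(s,t/\e)\ \text{ in }D,\qquad\varphi|_{\p D}=0 .
\]
The source is bounded and has bounded support, so $\varphi[\Om]\in W^{2,r}_{\rm loc}(\overline D)$ for all $r<\infty$. We regard $\Psi[\Om]:=\tilde\chi\varphi[\Om]/\e$ as a function of $(s,Y)$.

\begin{lemma}\label{lemstream}
Let $\e$ be small, $\varphi=\varphi[\Om]$, $\Psi=\Psi[\Om]$ and $\Phi=\G_0(h_*\Om)$. Then
\begin{gather}
[\Psi_s]_0+[\Psi_Y]_0\le C\|\Om\|_X,\label{st1}\\
\big\|\Psi_Y|_{Y=0}+h_*M_\e\Om\big\|_{A^1}\le C\e\|\Om\|_X,\label{st2}\\
[(\Psi-\Phi)_Y]_0\le C\e\|\Om\|_X,\qquad[(1+Y)^{-1}(\Psi-\Phi)_s]_0\le C\e\|\Om\|_{X_+},\label{st3}\\
\sup_{D\setminus\{t\le2T\}}|\na\varphi|\le C\e\|\Om\|_X,\qquad\sup_D(1+|x|)|\na\varphi|\le C\beta^{-1}\|\Om\|_X.\label{st4}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{lemcoord}, the $n$-th Fourier coefficient of $\chi h-h_*$ at $t=\e Y$ is at most $Cte^{Ct}\langle n\rangle^{-3}\le C\e e^{Y/4}\langle n\rangle^{-3}$. Therefore
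\begin{equation}\label{hdiff}
\|(\chi h-h_*)\Om\|_{1,1/4}\le C\e\|\Om\|_X .
\end{equation}
By \eqref{product} and $t\ge c\rho$, we have $|\varphi_{\rho\rho}+\varphi_{\theta\theta}|\le C\e^{-1}e^{-c\rho/\e}\|\Om\|_X$ for all $\rho>0$. Comparison with a multiple of $\e(1-e^{-c\rho/\e})$ gives
\begin{equation}\label{supphi}
|\varphi|\le C\e\|\Om\|_X\quad\text{in }D .
\end{equation}
On $\mathcal C$ write
\[
\varphi/\e=\G_\e(\chi h\Om)+H .
\]
The function $H$ is harmonic in $(s,t)$ and vanishes at $t=0$. It is bounded by $C\|\Om\|_X$, by \eqref{green1}, \eqref{hdiff} and \eqref{supphi}. Since $T\ge c$, odd reflection and interior estimates give
\begin{equation}\label{Hbound}
|\na^k_{s,t}H|\le C_k\|\Om\|_X,\qquad|\p_s^kH|\le C_k\e Y\|\Om\|_X\qquad\text{for }t\le4T .
\end{equation}
Now \eqref{st1} follows from \eqref{green1}, \eqref{hdiff} and \eqref{Hbound}.

On the wall,
\[
\Psi_Y+h_*M_\e\Om=\e H_t-M_\e\big((\chi h-h_*)\Om\big)-\big(M_\e(h_*\Om)-h_*M_\e\Om\big).
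\]
The first two terms are controlled by \eqref{Hbound} and \eqref{hdiff}. The $n$-th coefficient of the commutator is
\[
\sum_{n'}(h_*)_{n-n'}\int_0^\infty\big(e^{-\e|n|Y}-e^{-\e|n'|Y}\big)\Om_{n'}\,dY .
\]
The bracket is at most $\e|n-n'|Y$ in modulus, and $h_*$ is smooth. This proves \eqref{st2}.

For $\p=\p_s$ or $\p_Y$,
\begin{align*}
\p(\Psi-\Phi)={}&\tilde\chi\,\p\G_\e\big((\chi h-h_*)\Om\big)+\tilde\chi\,\p(\G_\e-\G_0)(h_*\Om)+\tilde\chi\,\p H\\
&+(\tilde\chi-1)\p\Phi+(\p\tilde\chi)\varphi/\e .
\end{align*}
We bound the first term by \eqref{green1} and \eqref{hdiff}, the second by \eqref{green2}, and the third by \eqref{Hbound} and $\p_Y=\e\p_t$. For the last two we use $|1-\tilde\chi|\le C\e Y$, $|\p_Y\tilde\chi|\le C\e$ and $[Y\Phi_Y]_0+[\Phi_s]_0\le C\|\Om\|_X$. This gives \eqref{st3}.

On $\{t\le2T\}$ we have $\na\varphi=\Psi_Y\na t+\e\Psi_s\na s$, so $|\na\varphi|\le C\|\Om\|_X$ there. On the curve $\{t=2T\}$, \eqref{st3} and \eqref{decay} improve this to $C\e\|\Om\|_X$. Outside that curve $\varphi$ is bounded and harmonic, and the maximum principle for $\na\varphi$ gives the first bound in \eqref{st4}. For $|x|\ge C/\beta$, \eqref{supphi} and the interior gradient estimate give $|\na\varphi|\le C\|\Om\|_X/|x|$. The second bound follows.
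\end{proof}

\section{Linear estimates on the whole plane}\label{sec4}

Let $Z$ be the Banach space of divergence-free fields $\bv=(v_1,v_2)$ on $\R^2$, and $W$ the space of fields $\bg$ on $\R^2$, with the norms
\begin{align*}
\|\bv\|_Z&=\|\bv\|_6+\|v_2\|_3+\|\p_1\bv\|_{6/5}+\|\na\bv\|_{H^1(\R^2)}+\|\curl\bv\|_{H^2(K_1)},\\
\|\bg\|_W&=\|\bg\|_{6/5}+\|\bg\|_2+\|\curl\bg\|_{L^2(K_2)} .
\end{align*}
Since $Z\subset W^{1,6}(\R^2)$, each $\bv\in Z$ is bounded by $C\|\bv\|_Z$ and tends to zero at infinity. We write $\varpi=\curl\bv$. For a divergence-free drift $\ba$ we put $|\ba|_*=\|(1+|x|)\ba\|_\infty$.

We have $\bv\cdot\na\bv=v_1\p_1\bv+v_2\p_2\bv$, $\curl(\bv\cdot\na\bv)=\bv\cdot\na\varpi$ and $\curl(\varpi\ba^\perp)=\ba\cdot\na\varpi$. H\"older's inequality with $\frac13+\frac12=\frac56$ therefore gives
\begin{equation}\label{quad}
\begin{aligned}
\|\bv\cdot\na\bv-\bv'\cdot\na\bv'\|_W&\le C\big(\|\bv\|_Z+\|\bv'\|_Z\big)\|\bv-\bv'\|_Z,\\
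\|\varpi\ba^\perp\|_W&\le C|\ba|_*\|\bv\|_Z .
\end{aligned}
\end{equation}
This use of the better decay of $v_2$ is taken from \cite[Chapter XII]{Ga}.

\subsection{Transport by a large drift}

\begin{proposition}\label{propout}
Let $\ba$ be divergence-free on $\R^2$ with $|\ba|_*\le\Lambda$. For every $\bg\in W$ there is a unique $\bv=:\mathcal R_{\ba}\bg\in Z$ whose vorticity solves
\begin{equation}\label{outer}
(\beta\be_1+\ba)\cdot\na\varpi-\e^2\Delta\varpi=\curl\bg\quad\text{in }\R^2 .
\end{equation}
It satisfies $\|\bv\|_Z\le\Lambda^N\|\bg\|_W$.
\end{proposition}

\begin{proof}
{\it Step 1: the Oseen system.} We use \cite[Theorem VII.4.1]{Ga} in dimension two with exponent $6/5$. It states that for $\mathsf R>0$ and $\bk\in L^{6/5}(\R^2)$, the system $\mathsf R\p_1\bv-\Delta\bv+\na\pi=\bk$, $\dv\bv=0$ has a solution with
\[
\mathsf R\|v_2\|_3+\mathsf R\|\p_1\bv\|_{6/5}+\mathsf R^{2/3}\|\bv\|_6+\mathsf R^{1/3}\|\na\bv\|_2\le C\|\bk\|_{6/5},
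\]
where $C$ is independent of $\mathsf R$. Apply it with $\mathsf R=\beta/\e^2$ and datum $\bk/\e^2$. For $\bk\in L^{6/5}\cap L^2$ we obtain a divergence-free field $\bv=\mathcal O\bk$ with $(\beta\p_1-\e^2\Delta)\varpi=\curl\bk$ and
\begin{equation}\label{oseen}
\|\bv\|_6+\|v_2\|_3+\|\p_1\bv\|_{6/5}+\|\na\bv\|_2\le C\Lambda^2\|\bk\|_{6/5},\qquad\|\na^2\bv\|_2\le C\Lambda^2\|\bk\|_2 .
\end{equation}
The last bound is Plancherel's theorem. Such a field is unique in $L^6$, because the difference of two of them has Fourier transform supported at the origin. In particular $\mathcal O$ is linear and vanishes on gradients.

A field $\bv\in Z$ solves \eqref{outer} exactly when $\bv=\mathcal O\bk$ with $\bk=\bg-\varpi\ba^\perp$. We thus consider, in $L^{6/5}\cap L^2$, the equations
\begin{equation}\label{homotopy}
\bk+\lambda(\curl\mathcal O\bk)\,\ba^\perp=\bg,\qquad0\le\lambda\le1 .
\end{equation}

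{\it Step 2: an a priori bound.} Let $\bk$ solve \eqref{homotopy}. Put $\bv=\mathcal O\bk$ and $\|\bg\|=\|\bg\|_{6/5}+\|\bg\|_2$. Then $\varpi\in H^1(\R^2)$ solves \eqref{outer} with $\lambda\ba$ in place of $\ba$. The drift is bounded and divergence-free, so testing with $\varpi$ gives
\begin{equation}\label{energy}
\e^2\|\na\varpi\|_2\le\|\bg\|_2 .
\end{equation}
Let $R\ge1$. Write $\ba=\na^\perp\psi$, where $\psi$ vanishes at some point of $\{|x|=R\}$. Then $|\psi|\le C\Lambda$ for $R\le|x|\le2R$. Split $\ba=\ba_1+\ba_2$ with $\ba_1=\na^\perp\big(\vartheta(|x|/R)\psi\big)$. The field $\ba_1$ is supported in $\{|x|\le2R\}$, and
\[
\|\ba_1\|_3\le C\Lambda,\qquad\|\ba_2\|_3\le C\Lambda R^{-1/3}.
\]
The key point is that $\ba_1^\perp$ is a gradient, so $\mathcal O\ba_1^\perp=0$. If $\bar\varpi$ is the mean of $\varpi$ over $\{|x|\le2R\}$, it follows that
\[
\bv=\mathcal O\big(\bg-\lambda(\varpi-\bar\varpi)\ba_1^\perp-\lambda\varpi\ba_2^\perp\big).
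\]
By \eqref{oseen} and the H\"older and Poincar\'e inequalities,
\[
\|\varpi\|_2\le C_1\Lambda^2\big(\|\bg\|_{6/5}+\Lambda R\|\na\varpi\|_2+\Lambda R^{-1/3}\|\varpi\|_2\big).
\]
Take $R=(2C_1\Lambda^3)^3$ to absorb the last term. Then \eqref{energy} yields $\|\varpi\|_2\le C\Lambda^{14}\|\bg\|$, and \eqref{homotopy} yields $\|\bk\|\le C\Lambda^{15}\|\bg\|$.

{\it Step 3: conclusion.} This bound is uniform in $\lambda$. By the method of continuity, \eqref{homotopy} is uniquely solvable for $\lambda=1$. Then \eqref{oseen} controls all terms of $\|\bv\|_Z$ but the last. Finally, \eqref{outer} and \eqref{energy} bound $\Delta\varpi$ in $L^2(K_2)$ by $\Lambda^N\|\bg\|_W$, and the interior $H^2$ estimate controls the last term.
\end{proof}

Subtracting two equations of the form \eqref{outer}, we also obtain
\begin{equation}\label{resolvent}
\mathcal R_{\ba}\bg-\mathcal R_{\ba'}\bg'=\mathcal R_{\ba}\big(\bg-\bg'-(\curl\mathcal R_{\ba'}\bg')(\ba-\ba')^\perp\big).
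\end{equation}

\subsection{The stream function of the outer vorticity}

For $\bv\in Z$ write $\bv=\na^\perp\psi$, where $\psi$ vanishes at a fixed point of $K$. Let $\psi^h$ be the bounded harmonic function in $D$ which equals $\psi$ on $\p D$. Put
\[
\varphi[\bv]=\psi-\psi^h,\qquad\Psi[\bv]=\tilde\chi\varphi[\bv]/\e .
\]
Then $\Delta\varphi[\bv]=\varpi$ in $D$, and $\varphi[\bv]=0$ on $\p D$.

\begin{lemma}\label{lemout}
We have $|\na^\perp\varphi[\bv]-\bv|\le C(1+|x|)^{-2}\|\bv\|_Z$ in $D$. For $\Psi=\Psi[\bv]$,
\[
[\Psi_s]_0+[\Psi_Y]_0+\big\|\Psi_Y|_{Y=0}\big\|_{A^1}\le\Lambda^N\|\bv\|_Z .
\]
\end{lemma}

\begin{proof}
Let $\|\bv\|_Z=1$. Since $\Delta\psi=\varpi\in H^2(K_1)$, the function $\psi$ is bounded in $H^4$ near $\p D$. By elliptic regularity, so is $\psi^h$. A bounded harmonic function has derivatives of size $O(|x|^{-2})$ at infinity, which proves the first claim.

The normal derivative of $\varphi[\bv]$ is bounded in $H^{5/2}(\p D)$, and $H^{5/2}(\T)\subset A^1$. This controls the trace. By Lemma \ref{lemcoord}, $\tilde\chi\varphi[\bv]$ has $H^3$ norm at most $\Lambda^N$ in the variables $(s,t)$. It remains to apply to its first derivatives the inequality
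\[
\sum_n\sup_t|G_n|\le C\sum_n\|G_n\|_{H^1(\R_+)}\le C\|G\|_{H^2(\T\times\R_+)}.\qedhere
\]
\end{proof}

\section{Existence for the coupled system and proof of the main results}\label{sec5}

\subsection{The coupled system}

Given $z=(\Om,\mu,\bv)\in X\times\R\times Z$, define $\Psi=\Psi[\Om]+\Psi[\bv]$ and
\[
\bu=\bU+\na^\perp\big(\varphi[\Om]+\varphi[\bv]\big)\ \text{ in }D,\qquad\bu=0\ \text{ in }K,\qquad\ba=\bu-\beta\be_1-\bv .
\]
Since $\bu\cdot\bn=0$ on $\p D$, both $\bu$ and $\ba$ are divergence-free on $\R^2$. The vorticity of $\bu$ in $D$ is $\omega=\e^{-1}\chi\Om+\varpi$.

The error caused by the cutoff will be expressed through
\begin{equation}\label{Edef}
J=\e\chi''\Om-\chi'\Psi_s\Om,\qquad\bE=\e\chi'(\Om_0-2\Om)\na t+\big(\p_s^{-1}(J-J_0)\big)\na s .
\end{equation}
Here the primes on $\chi$ are $t$-derivatives, the subscript $0$ denotes the zero frequency, and $\p_s^{-1}$ is the primitive with mean zero. The field $\bE$ is supported in $\{T\le t\le2T\}$. The coupled system is
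\begin{equation}\label{coupled}
\left\{\begin{array}{ll}
\Om_s-\Om_{YY}-\e^2\Om_{ss}=B(\Psi,\Om)&\text{in }\T\times\R_+,\\[3pt]
1+\Psi_Y|_{Y=0}=(1+\mu)j&\text{on }\T,\\[3pt]
\bu\cdot\na\varpi-\e^2\Delta\varpi=-\dv\bE&\text{in }\R^2 .
\end{array}\right.
\end{equation}

\begin{lemma}\label{lemglue}
If $z$ solves \eqref{coupled}, then $\gamma\bu|_D$ solves \eqref{ns} with wall speed $(1+\mu)f$. It is smooth up to the boundary, and $\na\bu\in L^2(D)$.
\end{lemma}

\begin{proof}
We have $B(\Psi,\Om)=(\Psi_s\Om)_Y-(\Psi_Y\Om)_s$. Integrating the zero frequency of the first equation from $Y=\infty$ therefore gives
\begin{equation}\label{flux}
\p_Y\Om_0+(\Psi_s\Om)_0=0 .
\end{equation}
It follows that $J_0=\e\p_t(\chi'\Om_0)$. By \eqref{operator} and the first equation,
\begin{align*}
h(\bu\cdot\na-\e^2\Delta)(\e^{-1}\chi\Om)&=-\chi'\Psi_s\Om-2\chi'\Om_Y-\e\chi''\Om\\
&=(J-J_0)+\e\p_t\big(\chi'(\Om_0-2\Om)\big)=h\dv\bE .
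\end{align*}
Together with the third equation, this gives $\dv(\omega\bu-\e^2\na\omega)=0$ in $D$. By elliptic regularity, $\bu$ is smooth in $D$.

Next we show that the pressure is single-valued. Since
\begin{equation}\label{lamb}
\bu\cdot\na\bu-\e^2\Delta\bu=\tfrac12\na|\bu|^2+(\omega\bu-\e^2\na\omega)^\perp,
\end{equation}
it suffices that $\omega\bu-\e^2\na\omega$ have zero flux through one curve around $K$. Consider the curves $\{t=t_1\}$ for almost every $t_1\in(0,T)$. The part $\e^{-1}\Om$ of $\omega$ contributes $-2\pi\big((\Psi_s\Om)_0+\p_Y\Om_0\big)$, which vanishes by \eqref{flux}. The part $\varpi$ contributes zero, because $\varpi\bu-\e^2\na\varpi$ is divergence-free in all of $K\cup\{t<T\}$.

The boundary condition follows from the second equation and \eqref{operator}. Thus $\gamma\bu\in H^1_{\rm loc}(\overline D)$ is a weak solution with smooth boundary data, and the regularity theory of the Stokes system makes it smooth up to $\p D$. For large $|x|$, the field $\bu-\bU-\bv$ is $\na^\perp$ of a bounded harmonic function. Hence $\bu\to\beta\be_1$ and $\na\bu\in L^2(D)$.
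\end{proof}

\subsection{Existence for the coupled system}

From now on $\gamma\in I:=[\gamma_0-d,\gamma_0+d]$, so that $\eta\le Cd$. By Lemma \ref{lemcoord} there is $c_0>0$ such that
\[
e^{-T/(2\e)}\le\sigma^2,\qquad\text{where }\sigma:=\delta^{\,c_0/\sqrt\nu}.
\]
We have $\delta\le1/2$ and $\Lambda\le C/(\delta\sqrt\nu)$. So for each fixed $N$,
\begin{equation}\label{beat}
\Lambda^N\sigma^{1/2}\le\e
\end{equation}
once $\nu_0$ is small, uniformly in $\delta$. We use the norm
\[
\|z\|=\|\Om\|_X+|\mu|+\sigma^{-1}\|\bv\|_Z,
\]
which does not depend on $\gamma$.

\begin{proposition}\label{propfix}
Let $d_0$ and $\nu_0$ be small. For each $\gamma\in I$, system \eqref{coupled} has a solution $z_\gamma$, continuous in $\gamma$, with
\begin{equation}\label{error}
\|z_\gamma-(\Om^a,\mu^a,0)\|\le C_2d\sqrt\nu .
\end{equation}
\end{proposition}

\begin{proof}
Define $\mathcal T_\gamma z=(\tilde\Om,\tilde\mu,\tilde\bv)$ by
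\begin{align*}
(\tilde\Om,\tilde\mu)&=S_\e\Big(B(\Psi,\Om),\ (1+\mu)(1-j)+\Psi_Y|_{Y=0}+h_*M_\e\Om\Big),\\
\tilde\bv&=\mathcal R_{\ba}\big(-\bv\cdot\na\bv-\bE^\perp\big).
\end{align*}
By \eqref{lin} and \eqref{outer}, a fixed point of $\mathcal T_\gamma$ solves \eqref{coupled}.

{\it Step 1: contraction.} Let $\|z\|,\|z'\|\le r\le1$. The function $\Psi$ is linear in $z$. By \eqref{st1}, \eqref{st2}, Lemma \ref{lemout} and \eqref{beat},
\begin{equation}\label{Psi}
[\Psi_s]_0+[\Psi_Y]_0\le C\|z\|,\qquad\big\|\Psi_Y|_{Y=0}+h_*M_\e\Om\big\|_{A^1}\le C\e\|z\| .
\end{equation}
Since $B$ is bilinear and $\|1-j\|_{A^1}\le Cd$, Proposition \ref{propin} and \eqref{product} give
\[
\|\tilde\Om-\tilde\Om'\|_X+|\tilde\mu-\tilde\mu'|\le C(r+d+\e)\|z-z'\| .
\]
By \eqref{Ufar}, \eqref{st4} and Lemma \ref{lemout},
\[
|\ba|_*\le C/\beta\le\Lambda,\qquad|\ba-\ba'|_*\le\Lambda\|z-z'\| ,
\]
so $\tilde\bv$ is well defined. The support of $\bE$ is disjoint from $K_2$ and has area at most $C\beta^{-2}$. On it, $|\Om|\le\sigma^2\|\Om\|_X$ by \eqref{product}. Hence \eqref{Edef} and \eqref{Psi} give $\|(\bE-\bE')^\perp\|_W\le\Lambda^N\sigma^2\|z-z'\|$, and $\bE=0$ when $z=0$. Also $\|\bv\|_Z\le\sigma\|z\|$. Proposition \ref{propout}, \eqref{quad} and \eqref{resolvent} now yield
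\begin{equation}\label{vtilde}
\|\tilde\bv\|_Z\le\Lambda^N\sigma^2\|z\|,\qquad\|\tilde\bv-\tilde\bv'\|_Z\le\Lambda^N\sigma^2\|z-z'\| .
\end{equation}
By \eqref{beat}, the Lipschitz constant of $\mathcal T_\gamma$ is at most $C(r+d+\e)$. Moreover $\|\mathcal T_\gamma0\|\le Cd$. Fix $r$ small, and then take $d_0$ and $\nu_0$ small. Then $\mathcal T_\gamma$ maps the ball $\|z\|\le r$ into itself with Lipschitz constant $1/2$. Its fixed point $z_\gamma$ satisfies
\begin{equation}\label{resid}
\|z_\gamma-z\|\le2\|\mathcal T_\gamma z-z\|\qquad\text{whenever }\|z\|\le r .
\end{equation}

{\it Step 2: the error.} Take $z=(\Om^a,\mu^a,0)$, so that $\Psi=\Psi[\Om^a]$. The boundary condition in \eqref{limit} reads $h_*M_0\Om^a+\mu^a=(1+\mu^a)(1-j)$. Therefore $(\tilde\Om-\Om^a,\tilde\mu-\mu^a)=S_\e(G,g)$ with
\begin{align*}
G&=B(\Psi-\Phi^a,\Om^a)+\e^2\Om^a_{ss},\\
g&=\big(\Psi_Y|_{Y=0}+h_*M_\e\Om^a\big)-h_*(M_\e-M_0)\Om^a .
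\end{align*}
Recall that $\|\Om^a\|_{X_+}\le Cd$. The stronger weight of $X_+$ absorbs the factor $1+Y$ in \eqref{st3}, so $\|G\|_{0,1/2}\le C\e d$. By \eqref{st2} and \eqref{green2}, $\|g\|_{A^1}\le C\e d$. By \eqref{vtilde} and \eqref{beat}, $\sigma^{-1}\|\tilde\bv\|_Z\le C\e d$. Now \eqref{error} follows from Proposition \ref{propin} and \eqref{resid}.

{\it Step 3: continuity.} Apply \eqref{resid} with $z=z_{\gamma'}$. It then suffices to show that $\gamma\mapsto\mathcal T_\gamma z$ is continuous for each fixed $z$. The quantities $\e,\beta,T,h,j$ and the coordinates $(s,t)$ depend smoothly on $\gamma$.

The linear maps $\Om\mapsto\Psi[\Om],\ \na\varphi[\Om],\ M_\e\Om$ are bounded, uniformly for $\gamma\in I$, in the norms of \eqref{st1}, \eqref{st2} and \eqref{st4}. Their values are continuous in $\gamma$ when $\Om$ is smooth with bounded support, and hence for all $\Om\in X$ by density. The function $\varphi[\bv]$ does not depend on $\gamma$, and composition with a smooth family of diffeomorphisms is strongly continuous in $H^3$ and in $H^{5/2}(\T)$. So $\Psi[\bv]$ is continuous in the norms of Lemma \ref{lemout}. It follows that the two arguments of $S_\e$, the drift $\ba$ and the field $\bE^\perp$ are continuous in their respective norms.

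The operator $S_\e$ is strongly continuous in $\gamma$, by its explicit formulas and dominated convergence. Finally, \eqref{outer} multiplied by $\gamma$ reads
\[
(\delta\be_1+\gamma\ba)\cdot\na\varpi-\nu\Delta\varpi=\curl(\gamma\bg).
\]
Thus $\gamma$ enters only through $\gamma\ba$ and $\gamma\bg$, and subtraction as in \eqref{resolvent} shows that $\tilde\bv$ is continuous.
\end{proof}

\subsection{Proof of Theorem \ref{thgen}}

{\it Choice of the circulation.} Let $\mu(\gamma)$ be the second component of $z_\gamma$. Put $\gamma_\pm=\gamma_0\pm4C_2d\sqrt\nu$, which lie in $I$ for small $\nu_0$. By \eqref{appbound} and \eqref{error}, $\mu(\gamma_-)\le0\le\mu(\gamma_+)$. So $\mu$ vanishes at some $\gamma_\nu\in[\gamma_-,\gamma_+]$. Fix $\gamma=\gamma_\nu$. By Lemma \ref{lemglue}, $\bu^\nu=\gamma\bu$ solves \eqref{ns} and has the stated regularity.

{\it The velocity.} Outside $\{t\le2T\}$ we have $\bu=\bU+O(\e d)$, by \eqref{st4}, Lemma \ref{lemout} and \eqref{error}. In $\{t\le2T\}$, estimates \eqref{error}, \eqref{Psi} and \eqref{st3} give
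\[
\bu=(1+\Psi_Y)\bU+\e\Psi_s\na^\perp s=\big(1+\Phi^a_Y(s,t/\e)\big)\bU+O(\e d).
\]
Since $|\gamma-\gamma_0|\le C\e d$, we have $\gamma\bU=\bu^e_{\gamma_0}+O(\e d)$. By \eqref{appbound}, we may also replace the function $\Phi^a_Y$ by the one belonging to $\gamma_0$, at the cost $O(\e d)$. Where $y\ge r_1$ we have $t\ge c$, so $\Phi^a_Y(s,t/\e)=O(\e d)$ by \eqref{decay}. Where $y\le r_1$, with $q$ and $s(l)$ as in \eqref{updef},
\[
s=s(l)+O(y+\e d),\qquad\frac t\e=\frac{q\zeta}{\sqrt{\gamma_0}}\big(1+O(y+\e d)\big),\qquad\gamma\bU=q\bt+O(y+\e d).
\]
Also $t/\e\ge c\zeta$ there. By \eqref{decay} and $y=\sqrt\nu\,\zeta$,
\[
\big|\gamma\,\Phi^a_Y(s,t/\e)\,\bU-u_p\bt\big|\le Cd\,(y+\e d)(1+\zeta)e^{-c\zeta}\le Cd\sqrt\nu .
\]
This proves \eqref{main1}.

{\it The force.} Let $p$ be the pressure belonging to $\bu$. Choose $R_0=C/\beta$ with $K\cup\mathcal C\subset\{|x|<R_0\}$. Conservation of momentum gives, for all $R>R_0$,
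\[
\gamma^{-2}\bF=\mathcal F_R(\bu,p):=\int_{|x|=R}\big(\e^2(\na\bu+\na\bu^T)-pI-\bu\otimes\bu\big)\be_r\,dl .
\]
For $|x|>R_0$, the field $\bu'=\bu-\bv$ is divergence-free and curl-free, and it has the expansion \eqref{Ufar}. With $p'=-|\bu'|^2/2$ it solves the Navier--Stokes equations there. So $\mathcal F_R(\bu',p')$ is independent of $R$, and letting $R\to\infty$ gives
\[
\mathcal F_R(\bu',p')=\beta\int_0^{2\pi}\big((\be_1\cdot\be_\theta)\be_r-(\be_1\cdot\be_r)\be_\theta\big)d\theta=-2\pi\beta\be_2 .
\]
Let $\Pi=p+|\bu|^2/2$. By \eqref{lamb}, $\na\Pi=-(\varpi\bu-\e^2\na\varpi)^\perp$ for $|x|>R_0$. Normalize $p$ so that $\Pi$ has mean zero on $\mathcal A=\{R_0<|x|<2R_0\}$. We have $p-p'=\Pi-\bu'\cdot\bv-|\bv|^2/2$, and $|\bu|+|\bu'|\le C$. Averaging over $R\in(R_0,2R_0)$ and applying Poincar\'e's inequality to $\Pi$, we find
\[
|\gamma^{-2}\bF+2\pi\beta\be_2|\le\frac C{R_0}\int_{\mathcal A}\big(|\na\bv|+|\bv|+|\Pi|\big)dx\le\Lambda^N\|\bv\|_Z\le\Lambda^N\sigma .
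\]
Since $\gamma^2\beta=\gamma\delta$, \eqref{beat} gives $|\bF+2\pi\gamma\delta\be_2|\le\sigma^{1/2}$. This is \eqref{main2}.\qed

\subsection{Proof of Theorem \ref{thcyl}}

Here $m(x)=x$ and $f-q_1=2\delta\sin\theta$, so $d\le C\delta$. For small $\delta_0$, Theorem \ref{thgen} applies with $\delta_1=1/4$. Since $|u_p|\le C\delta e^{-c\zeta}$, the truncation of $u_p$ in \eqref{main1} may be dropped. For small $\nu_0$ we have $\delta^{c/\sqrt\nu}\le\delta^2\sqrt\nu$, so \eqref{main1} and \eqref{main2} give the bounds on the drag and the lift. Finally, with $q=\gamma_0-2\delta\sin\theta$,
\[
\int_0^{2\pi}q(1-q^2)\,d\theta=2\pi\gamma_0\big(1-\gamma_0^2-6\delta^2\big).
\]
By \eqref{FL} this is $O(\delta^3)$, which proves \eqref{glauert}.\qed

\section{Construction of the approximate solution}\label{sec6}

This section proves Proposition \ref{propapp}. Periodic layers of small amplitude were constructed in \cite{DIN}, with the outer speed an unknown multiple of a given function. We need a different family of outer speeds, the norm of $X_+$, and the dependence on $\gamma$, so we give a proof based on Proposition \ref{propin}.

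\subsection{Solvability and dependence on the circulation}

System \eqref{limit} is equivalent to
\begin{equation}\label{limfix}
(\Om,\mu)=S_0\big(B(\Phi,\Om),\,(1+\mu)(1-j)\big),\qquad\Phi=\G_0(h_*\Om).
\end{equation}
By \eqref{product} and \eqref{green1},
\[
\big\|B(\G_0(h_*\Om),\Om')\big\|_{1,2/3}\le C\|\Om\|_{X_+}\|\Om'\|_{X_+} .
\]
Also $\|1-j\|_{A^2}\le C\eta$. For small $\eta_0$, the right side of \eqref{limfix} is therefore a contraction on a fixed small ball of $X_+\times\R$. Its fixed point $(\Om^a,\mu^a)$ has norm at most $C\eta$. The map is $C^1$ in $(\Om,\mu,\gamma)$, so the fixed point is $C^1$ in $\gamma$.

Let a dot denote $\p_\gamma$ at fixed $(s,Y)$. Differentiating \eqref{limit} gives $(\dot\Om^a,\dot\mu^a)=S_0(G,g)$, where
\[
\|G\|_{1,2/3}\le C\eta\big(\|\dot\Om^a\|_{X_+}+\eta\big),\qquad g=\dot\mu^a(1-j)-(1+\mu^a)\p_\gamma j-\dot h_*M_0\Om^a .
\]
The point $l$ of $\p D$ with coordinate $s$ depends smoothly on $\gamma$. By \eqref{euler},
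\[
\p_\gamma j=-\frac j{\gamma-2\delta\sin\theta}+\dot l\,\p_l\Big(\frac f{q_\gamma}\Big)=-\frac1{\gamma-2\delta\sin\theta}+O(\eta)\quad\text{in }A^2 .
\]
After absorbing the small terms, Proposition \ref{propin} gives $\|\dot\Om^a\|_{X_+}+|\dot\mu^a|\le C$, and then
\[
(\dot\Om^a,\dot\mu^a)=S_0\big(0,(\gamma-2\delta\sin\theta)^{-1}\big)+O(\eta).
\]
By the last assertion of Proposition \ref{propin}, the second component of the main term is a weighted mean of $(\gamma-2\delta\sin\theta)^{-1}\ge1/3$. Hence $\dot\mu^a\ge1/4$ for small $\eta_0$, and \eqref{appbound} is proved. Since $|\mu^a|\le Cd$ at $\gamma=1$, the function $\mu^a$ has a zero $\gamma_0$ with $|\gamma_0-1|\le Cd$ when $d_0$ is small.

\subsection{Return to the Prandtl variables}

Let $\gamma=\gamma_0$ and $q=q_{\gamma_0}$. On the wall $ds/dl=q/\gamma$. Put $Y=q\zeta/\sqrt\gamma$ and
\[
P(l,\zeta)=\sqrt\gamma\,\big(Y+\Phi^a(s(l),Y)\big),\qquad\bar u=\p_\zeta P=q+u_p,\qquad v_p=-\p_lP .
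\]
Since $\mu^a=0$, the boundary conditions and the divergence condition in \eqref{prandtl} hold. By \eqref{decay}, $u_p$ and its first derivatives are $O(de^{-c\zeta})$.

We have $\p_\zeta\bar u=\gamma^{3/2}\Om^a$, and the Jacobian of $(l,\zeta)\mapsto(s,Y)$ is $q^2\gamma^{-3/2}$. Hence
\[
\p_\zeta\big(\bar u\p_l\bar u+v_p\p_\zeta\bar u-\p_\zeta^2\bar u-q\p_lq\big)=\sqrt\gamma\,q^2\big(\Om^a_s-\Om^a_{YY}-B(\Phi^a,\Om^a)\big)=0 .
\]
The bracket on the left is integrable in $\zeta$, so it vanishes. This proves \eqref{prandtl}. It also shows that $\p_\zeta^2\bar u$ is continuous and decays exponentially.

\subsection{The selection identity}

For small $d_0$ we have $\bar u\ge c$, so we may use the von Mises variables $(l,P)$. In these variables $Q=\bar u^2-q^2$ solves $\p_lQ=\bar u\,\p_P^2Q$. For fixed $P$, periodicity and $\int_{\p D}q\p_lq\,dl=0$ give
\[
\int_{\p D}q\,\p_P^2Q\,dl=\int_{\p D}\Big(2q\,\p_l\bar u-\frac{2q^2\p_lq}{\bar u}\Big)dl=-2\int_{\p D}\p_lq\,\frac{(\bar u-q)^2}{\bar u}\,dl .
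\]
Multiply by $P$ and integrate over $P>0$. Since $Q|_{P=0}=f^2-q^2$ and $dP=\bar u\,d\zeta$, we obtain
\[
\int_{\p D}q(f^2-q^2)\,dl=-2\int_{\p D}\int_0^\infty\p_lq\;P\,u_p^2\,d\zeta\,dl .
\]
This is a form of the Feynman--Lagerstrom condition \cite{FL,DIN}. For constant $q$ it reduces to the Batchelor--Wood formula used in \cite{PZ,PZZ}. Since $0\le P\le C\zeta$ and $|u_p|\le Cde^{-c\zeta}$, it implies \eqref{FL}. The proof of Proposition \ref{propapp} is complete.\qed

\end{document}
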